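# Central limit theorem for Fermi gases interacting through the Coulomb potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ fermions on the three-dimensional torus in the mean-field and semiclassical limit, with a Coulomb interaction of either sign and without cutoff. For a class of inhomogeneous Slater determinants, and for times of order one, we approximate the many-body wave function in norm by the Hartree evolution dressed with a Bogoliubov state of particle–hole pairs. This gives a derivation of the Hartree and Vlasov–Poisson equations for these data. We then show that one-particle observables fluctuate on the scale $N^{1/3}$ and satisfy a central limit theorem.

## 1 Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with normalized Lebesgue measure, and let $e_k(x)=e^{ik\cdot x}$. We study $N$ fermions with Hamiltonian
$$
H_N=\sum_{j=1}^N\Big(-\frac{\hbar^2}{2}\Delta_{x_j}+W(x_j)\Big)+\frac1N\sum_{i<j}V(x_i-x_j),\qquad V=\sigma\sum_{k\in\mathbb Z^3\setminus\{0\}}\frac{e_k}{|k|^2},
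$$
on the antisymmetric subspace of $L^2(\mathbb T^{3N})$. The external potential $W$ is real and smooth, and $\sigma\in\mathbb R$ is arbitrary. For large $k_F$ we set
$$
B_F=\{q\in\mathbb Z^3:|q|\le k_F\},\qquad N=|B_F|,\qquad \hbar=k_F^{-1},\qquad M=N\hbar .
$$
Thus $\hbar$ is of order $N^{-1/3}$ and $M$ is of order $\hbar^{-2}$.

The state at time $t$ is $\psi_{N,t}=e^{-iH_Nt/\hbar}\psi_{N,0}$. If $\psi_{N,0}$ is a Slater determinant, its orbitals are expected to follow the Hartree equations
$$
i\hbar\partial_t\varphi_{q,t}=h_t\varphi_{q,t},\qquad h_t=-\frac{\hbar^2}{2}\Delta+W+V*\rho_t,\qquad \rho_t=\frac1N\sum_{q\in B_F}|\varphi_{q,t}|^2. \tag{1.1}
$$
For regular interactions, the Vlasov equation was derived in [NS, Sp] and the Hartree and Hartree–Fock equations in [EESY, BPS]. The Coulomb case is treated in [PRSS] under an assumption on the solution of the Hartree–Fock equation, which is verified there only for translation invariant states. For mixed states, [CLS] covers the potentials $|x|^{-a}$ with $a<1/2$. It reaches the Coulomb potential only with a cutoff or for times that vanish with $\hbar$.

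These results concern reduced densities. A norm approximation was obtained in [BNPSS] for regular potentials and for excitations of the stationary Fermi ball, by treating particle–hole pairs as bosons. For Coulomb systems, bosonization has been used to compute the correlation energy; see [CHN].

More is known for bosons, where central limit theorems were proved in [BKS, BSS, R, COS]. Our starting point is the scheme by which Rademacher [R] treats singular potentials. One factors out the mean-field state and approximates the excitations in norm by a Bogoliubov state that carries the correlations. One-particle observables then act as linear fields, and are therefore Gaussian.

We carry out this scheme for fermions with Coulomb interaction. The norm approximation, which [R] takes from [BNNS], has to be constructed here, and this is the main part of the paper. To our knowledge, the results are the first norm approximation and the first central limit theorem around a non-stationary Hartree solution for Coulomb fermions. They need no assumption on that solution. They are, however, limited to the initial data (1.2) and to times before the lifespan $T_*$ defined below.

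### 1.1 Norm approximation

*Initial data.* Fix a smooth orientation preserving diffeomorphism $\Xi$ of $\mathbb T^3$ and a real function $S\in C^\infty(\mathbb T^3)$. The operator $U_0f=(\det\nabla\Xi)^{1/2}e^{iS/\hbar}f\circ\Xi$ is unitary. We take
$$
\psi_{N,0}=\bigwedge_{q\in B_F}\varphi_{q,0},\qquad \varphi_{q,0}=U_0e_q . \tag{1.2}
$$
Orbitals of this kind are familiar from density functional theory [ZM]. The initial density is $\det\nabla\Xi$. By Moser's theorem it can be any smooth positive probability density.

*Lifespan.* For $|\xi|\le1$, let $r(t,x,\xi)$ and $u(t,x,\xi)$ solve the multi-fluid Euler–Poisson system
$$
\partial_tu+u\cdot\nabla u=-\nabla(W+V*\varrho),\qquad \partial_tr+u\cdot\nabla r+\tfrac12r\operatorname{div}u=0,\qquad \varrho=\frac{3}{4\pi}\int_{|\xi|\le1}r^2\,d\xi, \tag{1.3}
$$
with $r(0)=(\det\nabla\Xi)^{1/2}$ and $u(0)=\nabla S+(\nabla\Xi)^T\xi$. Let $T_*\in(0,\infty]$ be the lifespan of the smooth solution. It does not depend on $N$. The measure
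$$
f_t(x,p)=\frac3{4\pi}\int_{|\xi|\le1}r^2\,\delta(p-u)\,d\xi
$$
solves the Vlasov–Poisson equation $\partial_tf+p\cdot\nabla_xf-\nabla(W+V*\varrho)\cdot\nabla_pf=0$. Its initial value is $3/4\pi$ times an indicator function.

*Factoring out the Hartree flow.* Let $U_t$ solve $i\hbar\partial_tU_t=h_tU_t$ with the initial value $U_0$ above, so that $\varphi_{q,t}=U_te_q$. Let $P$ project onto the span of $\{e_q\}_{q\in B_F}$, and put
$$
Q=1-P,\qquad \omega_t=U_tPU_t^*,\qquad \Omega=\bigwedge_{q\in B_F}e_q .
$$
We describe the excitations through $(U_t^*)^{\otimes N}\psi_{N,t}$, which equals $\Omega$ at $t=0$.

*Pair excitations.* Let $\mathfrak h=\ell^2(B_F^c\times B_F)$. We identify its elements with Hilbert–Schmidt operators $A=QAP$. For $\alpha=(p,q)\in B_F^c\times B_F$ set
$$
b_\alpha^*=a_p^*a_q,\qquad b^*(A)=\sum_\alpha A_\alpha b^*_\alpha ,
$$
where $a_k^*$ creates a fermion in the state $e_k$. The operators $b_\alpha^*$ commute with each other. The number of pairs is $\mathcal N=\sum_{p\notin B_F}a_p^*a_p$.

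For a one-particle operator $O$, put $A_t(O)=QU_t^*OU_tP\in\mathfrak h$. We define two matrices on $\mathfrak h$,
$$
G_t=\frac\sigma M\sum_{k\ne0}\frac{|A_t(e_k)\rangle\langle A_t(e_k)|}{|k|^2},\qquad B_t=\frac\sigma M\sum_{k\neq0}\frac{A_t(e_k)\otimes A_t(e_{-k})}{|k|^2}. \tag{1.4}
$$
The first is self-adjoint and the second is symmetric. The exchange operator $X_t$ has the kernel $M^{-1}V(x-y)\omega_t(x,y)$, and we put $\chi_t=A_t(X_t)$.

*Correlation structure.* Let the symmetric matrix $K_t$ and the vector $\eta_t\in\mathfrak h$ solve
$$
\begin{aligned}
i\partial_tK&=B+GK+K\overline G+K\overline BK, & K_0&=0,\\
i\partial_t\eta&=(G+K\overline B)\eta-\chi-K\overline\chi, & \eta_0&=0 .
\end{aligned} \tag{1.5}
$$
Bars denote entrywise conjugation. Proposition 1.3 shows that these equations are solvable. With $n_*=\lfloor\hbar^{-1/10}\rfloor$, define
$$
\mathcal S_t=b^*(\eta_t)+\frac12\sum_{\alpha,\beta}(K_t)_{\alpha\beta}b^*_\alpha b^*_\beta,\qquad 
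\Psi_t=\frac{\mathbf 1(\mathcal N\le n_*)e^{\mathcal S_t}\Omega}{\|\mathbf 1(\mathcal N\le n_*)e^{\mathcal S_t}\Omega\|}. \tag{1.6}
$$
This is a coupled-cluster ansatz. Its relation to the random phase approximation through a Riccati equation is known in quantum chemistry [SHS].

**Theorem 1.1.** *Let $T<T_*$ and $\kappa<1/6$. There are $C>0$ and real phases $\vartheta_N(t)$ such that, for large $N$ and all $t\in[0,T]$,*
$$
\big\|\psi_{N,t}-e^{i\vartheta_N(t)}U_t^{\otimes N}\Psi_t\big\|\le CN^{-\kappa}.
$$

Let $\gamma_{N,t}$ be the one-particle reduced density of $\psi_{N,t}$, normalized to have trace $N$. Let $\mathrm{Op}_\hbar$ denote the Weyl quantization.

**Corollary 1.2.** *Under the same assumptions, $\operatorname{tr}|\gamma_{N,t}-\omega_t|\le CN^{1-\kappa}$. Moreover, for every $J\in C_c^\infty(\mathbb T^3\times\mathbb R^3)$,*
$$
\frac1N\operatorname{tr}\mathrm{Op}_\hbar(J)\gamma_{N,t}\to\int Jf_t\qquad\text{uniformly in }t\in[0,T].
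$$

### 1.2 Bogoliubov transformation

Linearizing (1.1) in the direction $U_t(\zeta+\zeta^*)U_t^*$, with $\zeta\in\mathfrak h$, gives
$$
i\partial_t\zeta=G_t\zeta+B_t\overline\zeta. \tag{1.7}
$$
The solution operator $\Theta_t$ of (1.7) is real-linear and preserves $\operatorname{Im}\langle\cdot,\cdot\rangle$, so it is a Bogoliubov transformation of $\mathfrak h$. Let $\Theta_t^{\mathsf T}$ be its adjoint for $\operatorname{Re}\langle\cdot,\cdot\rangle$. The response to the exchange term is the solution of
$$
i\partial_t\mu=G_t\mu+B_t\overline\mu-\chi_t,\qquad\mu_0=0 .
$$
We write $\|\cdot\|$ for operator norms and $\|\cdot\|_2$ for $L^2$, $\ell^2$ and Hilbert–Schmidt norms. The next proposition is proved in Section 2.2.

**Proposition 1.3.** *Let $T<T_*$. For large $N$ and $t\in[0,T]$, the quantities $\|\Theta_t^{\pm1}\|$ and $\|\mu_t\|_2$ are bounded uniformly in $N$. The system (1.5) has a unique solution, and $\eta_t=\mu_t-K_t\overline{\mu_t}$. There is $\theta<1$, independent of $N$, such that*
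$$
\|K_t\|\le\theta,\qquad \|K_t\|_2\le C_\varepsilon N^\varepsilon\quad\text{for every }\varepsilon>0 .
$$
*For all $\zeta\in\mathfrak h$,*
$$
\big\|\Theta_t^{\mathsf T}(\zeta-K_t\overline\zeta)\big\|_2^2=\|\zeta\|_2^2-\|K_t\overline\zeta\|_2^2. \tag{1.8}
$$

### 1.3 Central limit theorem

For a bounded self-adjoint operator $O$ on $L^2(\mathbb T^3)$, which may depend on $N$, define
$$
\mathcal O_{N,t}=\sum_{j=1}^NO^{(j)}-\operatorname{tr}O\omega_t,\qquad m_t=2\operatorname{Re}\langle A_t(O),\mu_t\rangle,\qquad \Sigma_t=\|\Theta_t^{\mathsf T}A_t(O)\|_2^2 .
$$

**Theorem 1.4.** *Let $T<T_*$, $\kappa<1/6$ and $\varepsilon,C_0>0$. There is $C>0$ such that the following holds for large $N$ and $t\in[0,T]$. If $\|O\|\le1$ and $\|A_t(O)\|_2\le C_0$, then for all $s\in\mathbb R$*
$$
\Big|\langle\psi_{N,t},e^{is\mathcal O_{N,t}}\psi_{N,t}\rangle-e^{ism_t-s^2\Sigma_t/2}\Big|\le C\big(N^{-\kappa}+N^\varepsilon\|O\|\big)(1+|s|)^3 .
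$$
*In particular, let $O=M^{-1/2}F(x)$ with $F$ smooth, real and non-constant. Then $|m_t|\le C$ and $C^{-1}\le\Sigma_t\le C$, and $(\mathcal O_{N,t}-m_t)/\sqrt{\Sigma_t}$ converges in distribution to a standard Gaussian.*

Hence $\sum_jF(x_j)$ fluctuates on the scale $M^{1/2}$, which is of order $N^{1/3}$. The variance is transported by the linearized Hartree equation, and the exchange term enters through the mean. The theorem applies to real linear combinations of observables, so it also gives the joint law of commuting ones.

The proofs use no Gronwall estimate for the many-body evolution. We show that $\Psi_t$ solves the Schrödinger equation up to a small error in $L^2$, and conclude by unitarity. This is why the sign of $\sigma$ is irrelevant. The main obstacle is the source $B_t$, whose Hilbert–Schmidt norm we can only bound by $\hbar^{-1/2-\varepsilon}$. Its time integral is much smaller, because colliding particles separate. We prove this by combining Pauli blocking with a two-particle Morawetz estimate.

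## 2 Proof of Results

Fix $T<T_*$. All estimates hold for large $N$, uniformly in $t\in[0,T]$. We write $X\lesssim Y$ for $X\le CY$, and $X\prec Y$ if $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$. A quantity is *negligible* if it is $O(N^{-j})$ for every $j$.

Let $w=(1-\hbar^2\Delta)^{1/2}$ and $\|f\|_{H^s_\hbar}=\|w^sf\|_2$. On elements of $\mathfrak h$ and on matrices on $\mathfrak h$, the weight $w$ acts on the first particle index $p$. We often drop the index $t$.

### 2.1 Preliminaries

The first lemma is the WKB argument of Grenier [G], applied to all orbitals at once. See [AC] for a single orbital with Poisson interaction.

**Lemma 2.1** (Form of the orbitals)**.** *For $q\in B_F$ we have $\varphi_q=r_qe^{iS_q/\hbar}$, where $S_q$ is real and $u_q=\nabla S_q$ is periodic. For every $s$,*
$$
\|r_q-r(t,\cdot,\hbar q)\|_{H^s}+\|u_q-u(t,\cdot,\hbar q)\|_{H^{s+1}}\lesssim\hbar, \tag{2.1}
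$$
$$
\hbar|q-q'|\lesssim\inf_x|u_q(x)-u_{q'}(x)|,\qquad \|u_q-u_{q'}\|_{C^s}\lesssim\hbar|q-q'| . \tag{2.2}
$$

*Proof.* The ansatz solves (1.1) if
$$
\partial_tS_q+\tfrac12|u_q|^2+W+V*\rho=0,\qquad \partial_tr_q+u_q\cdot\nabla r_q+\tfrac12r_q\operatorname{div}u_q=\tfrac{i\hbar}2\Delta r_q,
$$
with $\rho=N^{-1}\sum_q|r_q|^2$. We estimate $(r_q,u_q)$ in $H^s\times H^{s+1}$, with $s\ge3$, and take the maximum over $q$.

No derivative is lost in the energy estimate. Indeed, the transport terms are handled by integration by parts, $i\hbar\Delta$ is skew-adjoint, $r_q\operatorname{div}u_q$ lies in $H^s$, and $\nabla V*$ maps $H^s$ to $H^{s+1}$. This gives local existence, uniformly in $\hbar$. The same argument applies to (1.3) and shows $T_*>0$.

Let $E$ be the maximum over $q$ of the left side of (2.1). The equations for the differences have two inhomogeneous terms: $\frac{i\hbar}2\Delta r$, and the error of the Riemann sum for $\varrho$. Both are $O(\hbar)$. Hence $E(t)\lesssim\int_0^t(E+\hbar)$ as long as $E\le1$. Gronwall's lemma and continuation prove (2.1), and the upper bound in (2.2) follows.

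The graph of $u_q$ is transported by the classical flow of the potential $W+V*\rho_t$. This flow is uniformly bi-Lipschitz. At time zero, the label $\hbar q=(\nabla\Xi(x))^{-T}(p-\nabla S(x))$ is a locally Lipschitz function of the point $(x,p)$ on the graph. Following $(x,u_q(x))$ and $(x,u_{q'}(x))$ back to time zero gives the lower bound in (2.2). ∎

Since $r>0$, the functions $|r_q|$ are bounded above and below. The potential $W+V*\rho_t$ is bounded in every $C^s$, and its time derivative is bounded. Its commutator with $w^s$ gains a factor $\hbar$, so $U_t$ and $U_t^*$ are uniformly bounded on $H^s_\hbar$ for every $s\in\mathbb Z$.

Let $d_q=1+k_F-|q|$ be the depth of $q\in B_F$. Comparison with volumes gives, for $D,R\ge1$,
$$
\#\{q:d_q\le D\}\lesssim k_F^2D,\qquad \#\{q':d_{q'}\le D,\ |q'-q|\le R\}\lesssim R^2D. \tag{2.3}
$$

**Lemma 2.2** (Pauli blocking)**.** *For $k\ne0$, $q\in B_F$ and every $n$,*
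$$
\|QU_t^*e_k\varphi_q\|_2\le C_n(|k|/d_q)^n. \tag{2.4}
$$
*Moreover:*

1. *If $\hat f$ is supported in $|k|\le2L$, with $L\ge1$, then $\|A_t(f)\|_2^2\le C_\varepsilon M\min(L^{1+\varepsilon},k_F)\|f\|_2^2$.*
2. *For all $f\in H^1$, $\|wA_t(f)\|_2^2\lesssim M\|f\|_{H^1}^2$.*
3. *If the functions $f_q$ are bounded in $C^6$ uniformly in $q$, then $\sum_q\|wQU_t^*f_q\varphi_q\|_2^2\lesssim M$.*

*Proof.* Choose $g\in C_c^\infty(\mathbb R^3)$ with $g(\xi)=1-|\xi|^2$ for $|\xi|\le1$ and $g\le0$ elsewhere. Put $\mathfrak g=U_tg(-i\hbar\nabla)U_t^*$. We use Egorov's theorem and the invariance of the calculus under changes of variables [Z, Chapters 9, 11, 14]. They show that, up to a remainder of norm $O(\hbar^n)$, the operator $\mathfrak g$ is the quantization of a compactly supported symbol with uniformly bounded derivatives.

For such an operator, write $\operatorname{ad}_{\mathfrak g}^n(e_k)=e_kR_n$. Then
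$$
R_{n+1}=(e_{-k}\mathfrak ge_k-\mathfrak g)R_n+[\mathfrak g,R_n].
$$
Conjugation by $e_k$ translates the symbol by $\hbar k$, and a commutator gains a factor $\hbar$. By induction, $\|\operatorname{ad}^n_{\mathfrak g}(e_k)\|\lesssim(\hbar|k|)^n$.

Now $\mathfrak g\varphi_q=\lambda\varphi_q$ with $\lambda\ge\hbar(d_q-1)$, while $\mathfrak g\le0$ on the range of $1-\omega_t$. Since $(\mathfrak g-\lambda)^ne_k\varphi_q=\operatorname{ad}^n_{\mathfrak g}(e_k)\varphi_q$, we obtain (2.4) for $d_q\ge2$. For $d_q<2$ it is trivial.

The bound $\|A_t(f)\|_2^2\lesssim N\|f\|_2^2$ follows from $|\varphi_q|\lesssim1$. It proves (1) for $L>k_F$. For $L\le k_F$ we prove (1) with the weight $w$ included. Each $q$ with $d_q\le L^{1+\varepsilon}$ contributes at most $C\|f\|_2^2$. For the other $q$, we use (2.4) and $\|w\phi\|_2^2\le\|\phi\|_2\|w^2\phi\|_2$ to get
$$
\|wQU_t^*f\varphi_q\|_2^2\lesssim L^{3/2}(L/d_q)^n\|f\|_2^2 .
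$$
For large $n$, summation with (2.3) gives (1).

For (2), sum this weighted bound, with $\varepsilon=1/2$, over the dyadic pieces of $f$ with frequency below $k_F$. The remaining part of $f$ contributes at most $CN\hbar^2\|f\|_{H^1}^2$.

For (3), expand $f_q$ in a Fourier series. Then (2.4) and the same interpolation give $\|wQU_t^*f_q\varphi_q\|_2^2\lesssim d_q^{-2}$. The sum over $q$ is $O(k_F^2)$. ∎

We use a smooth dyadic decomposition $V=\sum_LV_L$, with $L=1,2,4,\dots$, where $\hat V_L$ is supported in $L/2\le|k|\le2L$. By Poisson summation,
$$
|V_L(z)|+L^{-1}|\nabla V_L(z)|\lesssim L\langle Lz\rangle^{-10},\qquad \|V_L\|_2\lesssim L^{-1/2}. \tag{2.5}
$$
Here $|z|$ is the distance to the origin in $\mathbb T^3$, and $\langle z\rangle=(1+|z|^2)^{1/2}$.

For a tensor $Y$ and a set $J$ of index positions, let $\|Y\|_J$ be the norm of $Y$ as a matrix from the indices in $J$ to the remaining ones. A matrix on $\mathfrak h$ has four indices $(p,q,p',q')$, which form two *pairs*. Its operator norm is $\|Y\|_J$ with $J$ a pair. We define:

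- $\delta(Y)$, the maximum of $\|Y\|_J$ over all $J$ with $|J|=1$;
- $|||Y|||$, the maximum of $\|Y\|_J$ over all nonempty proper $J$ that are not pairs.

For $a,b,c,d\in\mathbb Z^3$, let
$$
v_{ab,cd}=M^{-1}\langle U_te_a\otimes U_te_b,\ V(x_1-x_2)\,U_te_c\otimes U_te_d\rangle .
$$
We call $(a,c)$ and $(b,d)$ the two *vertices* of $v$. Comparison with (1.4) shows that $B_{pq,p'q'}=v_{pp',qq'}$ and $G_{pq,p'q'}=v_{pq',qp'}$.

**Lemma 2.3** (The interaction tensor)**.**

1. *Restrict one vertex to $B_F^c\times B_F$ or to $B_F\times B_F^c$. If $J$ is a single index of the other vertex, then $\|v\|_J\prec\hbar$.*
2. *Let $J$ contain one index of each vertex. If any of the four indices is restricted to $B_F$, then $\|v\|_J\lesssim\hbar$. Without any restriction, $\|v(w^{-1}\otimes1)\|\lesssim\hbar$.*
3. *For $Y=G$ and $Y=B$ we have $\|wY\|\lesssim1$, $\ \|Y\|_2\prec\hbar^{-1/2}$ and $|||Y|||\prec\hbar$.*

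*Proof.* For (1), take the vertex $(a,c)$ and apply $v$ to a vector $f$ in the index $d$. The squared norm of the result is
$$
M^{-2}\int|U_tf(y)|^2\,\|A_t(V(\cdot-y))\|_2^2\,dy .
$$
By Lemma 2.2(1) and (2.5), $\|A_t(V(\cdot-y))\|_2\prec M^{1/2}$. The other cases follow by conjugation and symmetry.

In (2), the matrix is unitarily equivalent to multiplication by $M^{-1}V(x_1-x_2)$. For $J=\{c,b\}$ one uses the conjugate orbitals in the second variable. Hardy's inequality gives $\|V(x_1-x_2)\Phi\|_2\lesssim\hbar^{-1}\|w_1\Phi\|_2$. Both claims follow, because $\|wP\|\lesssim1$ and $U_t$ is bounded on $H^1_\hbar$.

The first bound in (3) follows from (1.4) and Lemma 2.2(2). By Lemma 2.2(1), the part of (1.4) with $|k|$ of order $L$ has Hilbert–Schmidt norm at most $C_\varepsilon\min(L^{1+\varepsilon},k_F)L^{-1/2}$. Summing over $L$ gives the second bound. The third follows from (1) and (2). ∎

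The sums over $L$ converge uniformly in $t$, so $G_t$ and $B_t$ are continuous in Hilbert–Schmidt norm.

**Lemma 2.4** (The exchange term)**.** *We have $\|X_t\|\lesssim\hbar^{1/2}$ and $\|w\chi_t\|_2\lesssim1$.*

*Proof.* We have $\int|V(x-y)\omega_t(x,y)|\,dy\le\|V\|_2\,\omega_t(x,x)^{1/2}\lesssim N^{1/2}$. The Schur test gives the first bound.

For the second, write
$$
X_t\varphi_q=M^{-1}\sum_{q'\in B_F}\varphi_{q'}\,V*(\overline{\varphi_{q'}}\varphi_q).
$$
Fix $q'\ne q$, and put $\lambda=|q-q'|$ and $\phi=(S_q-S_{q'})/\hbar$. By (2.2),
$$
e^{-i\phi}(-\Delta)e^{i\phi}=|\nabla\phi|^2(1+\lambda^{-1}\mathcal D),\qquad |\nabla\phi|\gtrsim\lambda,
$$
where $\mathcal D$ is a differential operator whose coefficients are bounded in every $C^s$. A truncated Neumann series therefore gives, for any $n$, functions $c$ and $c'$ with
$$
-\Delta(ce^{i\phi})=(\overline{r_{q'}}r_q+c')e^{i\phi},\qquad \|c\|_{C^s}\lesssim\lambda^{-2},\qquad\|c'\|_{C^s}\lesssim\lambda^{-n}.
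$$
Convolve this identity with $V$. The mean of $ce^{i\phi}$ is $O(\lambda^{-n})$ by non-stationary phase. For large $n$ we obtain
$$
\|e^{-i\phi}\,V*(\overline{\varphi_{q'}}\varphi_q)\|_{C^6}\lesssim\langle q-q'\rangle^{-2}.
$$
This also holds for $q'=q$. Hence $X_t\varphi_q=f_q\varphi_q$ with $\|f_q\|_{C^6}\lesssim k_F/M\lesssim\hbar$. Lemma 2.2(3) now gives $\|w\chi_t\|_2^2\lesssim\hbar^2M\lesssim1$. ∎

The next lemma is the central estimate. It uses a semiclassical form of the interaction Morawetz inequality [CKSTT].

**Lemma 2.5** (Time integral of the source)**.** *We have $\big\|w\int_0^tB_s\,ds\big\|_2\prec1$.*

*Proof.* Let $\mathbb U_s=U_s\otimes U_s$ and $z=x_1-x_2$. For $q,q'\in B_F$ put
$$
F^L_{qq'}=\int_0^t\mathbb U_s^*g_s\,ds,\qquad g_s=V_L(z)\varphi_{q,s}(x_1)\varphi_{q',s}(x_2).
$$
For fixed hole indices $q,q'$, the kernel of $\int_0^tB_s\,ds$ is $M^{-1}\sum_L(Q\otimes Q)F^L_{qq'}$.

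*Step 1: Morawetz estimate.* Let $\psi_s=\mathbb U_s\psi$ with $\|\psi\|_{H^1_\hbar}=1$, and let $\Pi=-\frac{i\hbar}2(\nabla_1-\nabla_2)$ be the relative momentum. Choose a smooth periodic function $j(z)$ that equals $(|z|^2+L^{-2})^{1/2}$ for $|z|\le1$. We require its derivatives up to order four to be bounded for $|z|\ge1/2$, uniformly in $L$. With $\mathcal A=\nabla j\cdot\Pi+\Pi\cdot\nabla j$,
$$
\frac d{ds}\langle\psi_s,\mathcal A\psi_s\rangle=4\langle\Pi\psi_s,(\nabla^2j)\Pi\psi_s\rangle-\hbar^2\langle\psi_s,(\Delta^2j)\psi_s\rangle+O(1).
$$
The term $O(1)$ comes from the bounded force $\nabla(W+V*\rho_s)$. For $|z|\le1$ we have
$$
\nabla^2j\ge L\langle Lz\rangle^{-3},\qquad -\Delta^2j=15L^3\langle Lz\rangle^{-7}.
$$
The region $|z|>1$ contributes $O(1)$, and $\langle\psi_s,\mathcal A\psi_s\rangle=O(1)$. With $\Lambda=\langle Lz\rangle^{-7/2}$, integration in time gives
$$
\int_0^T\Big(L\|\Lambda\Pi\psi_s\|_2^2+\hbar^2L^3\|\Lambda\psi_s\|_2^2\Big)ds\lesssim1. \tag{2.6}
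$$

*Step 2: a bound for fixed holes.* We claim that
$$
\|F^L_{qq'}\|_{H^{-1}_\hbar}\lesssim\frac1{\hbar L(L+|q-q'|)}. \tag{2.7}
$$
Put $\mathcal E=L\langle Lz\rangle^{-9}$. Then $|g_s|\lesssim\mathcal E$ and $\|\mathcal E/\Lambda\|_2\lesssim L^{-1/2}$. The second term in (2.6) gives
$$
\int_0^T|\langle\psi_s,g_s\rangle|\,ds\lesssim\hbar^{-1}L^{-2}.
$$
By duality this proves (2.7) when $|q-q'|\le L$.

Otherwise, put $\nu=\hbar|q-q'|$ and $y=\frac12(u_q(x_1)-u_{q'}(x_1))$. By (2.2), the field $y/|y|^2$ and its gradient are $O(\nu^{-1})$. Lemma 2.1 and (2.5) give $\Pi g_s=yg_s+O(L^{-1}+\hbar L)\mathcal E$. Therefore
$$
g_s=\frac y{|y|^2}\cdot\Pi g_s+O\Big(\frac{L^{-1}+\hbar L}\nu\Big)\mathcal E .
$$
We integrate by parts and use (2.6):
$$
\int_0^T|\langle\psi_s,g_s\rangle|\,ds\lesssim\frac1{\nu L^{1/2}}\int_0^T\Big(\|\Lambda\Pi\psi_s\|_2+\hbar L\|\Lambda\psi_s\|_2+L^{-1}\Big)ds\lesssim\frac1{\nu L}.
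$$
This proves (2.7).

We also have $\|F^L_{qq'}\|_{H^n_\hbar}\lesssim(1+\hbar L)^n$ for every $n$. For $L\le k_F^2$, split $F^L_{qq'}$ at the frequency $N^\varepsilon(k_F+L)$. Use (2.7) on the low frequencies and the $H^n_\hbar$ bound on the high ones. This gives
$$
\|F^L_{qq'}\|_{H^1_\hbar}\prec\frac{(1+\hbar L)^2}{\hbar L(L+|q-q'|)}. \tag{2.8}
$$

*Step 3: summation over holes.* Let $L\le k_F$ and $D=N^\varepsilon L$. Expand $V_L$ in its Fourier series. By (2.4) and interpolation with $H^2_\hbar$, the function $(Q\otimes Q)F^L_{qq'}$ is negligible in $H^1_\hbar$ unless $d_q,d_{q'}\le D$. By (2.3),
$$
\sum_{d_q,d_{q'}\le D}\frac1{\hbar^2L^2(L+|q-q'|)^2}\lesssim\frac{k_F^2D\cdot D\log N}{\hbar^2L^2}\lesssim N^{3\varepsilon}M^2 .
$$
For $k_F<L\le k_F^2$, we sum (2.8) over all $N^2$ pairs and obtain $\sum_{q,q'}\|F^L_{qq'}\|^2_{H^1_\hbar}\prec N^2\hbar^2=M^2$. There are $O(\log N)$ scales in these two ranges.

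It remains to treat $V_>=\sum_{L>k_F^2}V_L$, which satisfies $\|V_>\|_2\lesssim\hbar$. Define $g_s$ with $V_>$ in place of $V_L$. Then $\|g_s\|_2+\hbar\|\partial_sg_s\|_2\lesssim\hbar$. The function $\phi_t=\mathbb U_t\int_0^t\mathbb U_s^*g_s\,ds$ solves
$$
\partial_t\phi=-\tfrac i\hbar(h_t\otimes1+1\otimes h_t)\phi+g .
$$
Differentiating in $t$ and using Duhamel's formula gives $\|\hbar\partial_t\phi\|_2\lesssim\hbar$. The equation then gives $\|\phi\|_{H^2_\hbar}\lesssim\hbar$. This part therefore contributes $O(N\hbar/M)=O(1)$. ∎

### 2.2 Proof of Proposition 1.3

The bounds on $\Theta_t^{\pm1}$ and $\mu_t$ follow from Lemmas 2.3 and 2.4.

The equation for $K$ has a unique local Hilbert–Schmidt solution. It is symmetric by uniqueness. Let $I_t$ solve $i\partial_tI=(G+K\overline B)I$ with $I_0=1$. The operators $1-KK^*$ and $II^*$ both solve
$$
i\partial_tD=(G+K\overline B)D-D(G+K\overline B)^*,\qquad D_0=1,
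$$
so they coincide. Hence $\|K\|\le1$. It follows that $\|I^{-1}\|\lesssim1$, and then that $\|K\|\le\theta<1$. The Hilbert–Schmidt norm of $K$ now obeys a linear differential inequality, so the solution extends to $[0,T]$.

Direct differentiation shows that $\eta=\mu-K\overline\mu$, and that $\Theta\zeta'-K\overline{\Theta\zeta'}=I\zeta'$ for all $\zeta'\in\mathfrak h$. Since $K$ is symmetric,
$$
\operatorname{Re}\langle\zeta-K\overline\zeta,\Theta\zeta'\rangle=\operatorname{Re}\langle\zeta,I\zeta'\rangle .
$$
Thus $\Theta^{\mathsf T}(\zeta-K\overline\zeta)=I^*\zeta$. Together with $II^*=1-KK^*$, this proves (1.8).

We finish by proving the stronger bounds
$$
\|wK\|_2+\|w\eta\|_2\prec1,\qquad|||K|||\prec\hbar. \tag{2.9}
$$
Regard (1.5) as a linear equation for $K$, with the bounded coefficient $\overline BK$ given. Lemma 2.3(3) yields
$$
\|wK_t\|_2\le\Big\|w\int_0^tB_s\,ds\Big\|_2+C\int_0^t\|wK_s\|_2\,ds .
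$$
Lemma 2.5 and Gronwall's lemma give $\|wK\|_2\prec1$. The bound on $w\eta$ follows from (1.5) and Lemma 2.4.

For matrices $Y,Y'$ on $\mathfrak h$,
$$
\delta(YY')\le\max\{\delta(Y)\|Y'\|,\ \|Y\|\delta(Y')\}.
$$
Inserting this in (1.5) gives $\delta(K)\prec\hbar$, again by Gronwall's lemma.

Finally, let $J$ contain one index of each pair. As a matrix from $J$ to its complement, $YY'$ has the form $\sum_\alpha C_\alpha\otimes D_\alpha$, where $\alpha$ is the contracted pair. The operator Cauchy–Schwarz inequality reads
$$
\Big\|\sum_\alpha C_\alpha\otimes D_\alpha\Big\|\le\Big\|\sum_\alpha C_\alpha C_\alpha^*\Big\|^{1/2}\Big\|\sum_\alpha D_\alpha^*D_\alpha\Big\|^{1/2}. \tag{2.10}
$$
It gives $\|YY'\|_J\le\delta(Y)\delta(Y')$. Since $\|B\|_J\lesssim\hbar$, integrating (1.5) proves the last bound in (2.9). ∎

### 2.3 Proof of Theorem 1.1

From now on, "creation operators" are those of excitations: $a_p^*$ for $p\notin B_F$, and $a_q$ for $q\in B_F$. Their adjoints annihilate $\Omega$, and normal ordering refers to this convention.

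Let $\mathcal Y$ be a normal ordered monomial of degree $d$ with kernel $Y$, and let $J$ be the set of annihilated indices. Then
$$
\|\mathcal Y\Phi\|\le C_d\|Y\|_J\,\|(\mathcal N+1)^{d/2}\Phi\|. \tag{2.11}
$$
If $J$ is empty or contains all indices, $\|Y\|_J$ means $\|Y\|_2$. To see (2.11), note that on a fixed sector $\mathcal Y$ applies $Y$ to $|J|$ variables, antisymmetrizes, and multiplies by the usual combinatorial factor.

We also use the commutator
$$
[b(A),b^*(A')]=\langle A,A'\rangle-\sum_{p,p'}(A'A^*)_{pp'}a_p^*a_{p'}-\sum_{q,q'}(A^*A')_{qq'}a_{q'}a_q^*. \tag{2.12}
$$
Estimates on quasi-bosonic operators of the following kind are in the spirit of [BNPSS, CHN].

**Lemma 2.6** (Number of pairs)**.** *For every $j$, $\|(\mathcal N+1)^j\Psi_t\|\prec1$. The components of $e^{\mathcal S_t}\Omega$ with $n_*-1\le\mathcal N\le n_*+2$ are negligible relative to the denominator in (1.6).*

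*Proof.* We work on the sectors $\mathcal N=n$ with $n\le n_*+2$.

By (2.12), $[b(\eta),b^*(\eta)]\le\|\eta\|_2^2$. Induction on $n$ shows that $b^*(\eta)$ has norm at most $\sqrt{n+1}\,\|\eta\|_2$ on the sector $n$.

Next, let $K_\beta\in\mathfrak h$ be the columns of $K$. Let $y_n$ be the norm of $\sum_\beta b^*(K_\beta)b(K_\beta)$ on the sector $n$. Equivalently, $y_n$ is the best constant in
$$
\Big\|\sum_\beta b^*(K_\beta)\Phi_\beta\Big\|^2\le y_n\sum_\beta\|\Phi_\beta\|^2,
$$
where the $\Phi_\beta$ lie in the sector $n-1$. Expand the square and commute with (2.12). There are three kinds of terms.

- The scalar part of the commutator contributes at most $\theta^2\sum_\beta\|\Phi_\beta\|^2$.
- The reordered term is $\sum_{\beta,\beta'}\langle b(K_{\beta'})\Phi_\beta,b(K_\beta)\Phi_{\beta'}\rangle$. By Cauchy–Schwarz it is at most $y_{n-1}\sum_\beta\|\Phi_\beta\|^2$.
- Each of the two remaining terms is a quadratic form in the vectors $a^\sharp_l\Phi_\beta$, where $a_l^\sharp$ annihilates a particle or a hole. Its matrix is a contraction of $K$ with $\overline K$ in one index, and has norm at most $\delta(K)^2$ by (2.10). Together they contribute at most $2n\delta(K)^2\sum_\beta\|\Phi_\beta\|^2$.

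Thus $y_n\le y_{n-1}+\theta^2+2n\delta(K)^2$. By (2.9), $y_n\le\theta_1^2n$ for a fixed $\theta_1\in(\theta,1)$.

Now let $\mathcal K=\sum K_{\alpha\beta}b_\alpha^*b_\beta^*$, and let $s_n$ be its norm on the sector $n$. Expand $[\mathcal K^*,\mathcal K]$ by Wick's theorem.

- The full contractions are bounded by $4\|K\|_2^2$.
- The contractions of one pair with one pair give $4\sum_\beta b^*(K_\beta)b(K_\beta)$.
- Every other term has degree at most six. Its kernel is a product of two matrix forms of $K$ and $\overline K$, and at least one of them is bounded by $|||K|||$. By (2.11), such a term has norm at most $C|||K|||(n+1)^3\le1$.

Since $\mathcal K^*\mathcal K=\mathcal K\mathcal K^*+[\mathcal K^*,\mathcal K]$, we obtain $s_n^2\le s_{n-2}^2+4\theta_1^2n+C(1+\|K\|_2^2)$. Therefore
$$
s_n\le\theta_1(n+2)+C(1+\|K\|_2)\sqrt{n+2}.
$$

The components $\Phi_n$ of $e^{\mathcal S}\Omega$ satisfy $n\Phi_n=b^*(\eta)\Phi_{n-1}+\mathcal K\Phi_{n-2}$. With $n_0=1+\|K\|_2+\|\eta\|_2$, this gives
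$$
\|\Phi_n\|\le\big(\theta_1+Cn_0n^{-1/2}\big)\max\{\|\Phi_{n-1}\|,\|\Phi_{n-2}\|\}.
$$
So the components decay geometrically for $C'n_0^2\le n\le n_*+2$. Since $n_0\prec1$, both claims follow. ∎

The vector $\Phi_t=(U_t^*)^{\otimes N}\psi_{N,t}$ solves $i\partial_t\Phi_t=\mathcal G_t\Phi_t$, where
$$
\mathcal G_t=\frac12\sum v_{ab,cd}\,a_a^*a_b^*a_da_c-\frac1\hbar\,d\Gamma\big(U_t^*(V*\rho_t)U_t\big).
$$
By Hardy's inequality, $\mathcal G_t$ is a symmetric operator defined on $H^1$. When we normal order, the direct contraction cancels the second term. We are left with
$$
\mathcal G_t=\text{const}+\frac12\sum v_{ab,cd}:\!a_a^*a_b^*a_da_c\!:\ -\ :\!d\Gamma(U_t^*X_tU_t)\!: . \tag{2.13}
$$

**Lemma 2.7** (Approximate solution)**.** *There is $c(t)\in\mathbb C$ such that $\|(\mathcal G_t-i\partial_t-c(t))\Psi_t\|\prec\hbar^{1/2}$.*

*Proof.* The operator $\mathcal S$ is an even polynomial in creation operators. By Wick's theorem, a normal ordered monomial $\mathcal Y$ therefore satisfies $\mathcal Ye^{\mathcal S}\Omega=Re^{\mathcal S}\Omega$, where $R$ is a polynomial in creation operators.

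The polynomial $R$ is a finite sum of contractions. In each of them, the annihilated indices of the kernel $Y$ are divided into groups. Each group is contracted with its own copy of $K$ or $\eta$, and all remaining indices carry creation operators.

Contracting two tensors along some indices multiplies their $\ell^2$ norms at worst. Since $\|K\|_2+\|\eta\|_2\prec1$, the kernel of a contraction has $\ell^2$ norm $\prec\|Y\|_J$ whenever $J$ is one of the groups or the union of all groups. We show that all contractions are $\prec\hbar^{1/2}$, apart from constants and terms that cancel against $i\partial_t\mathcal S$.

*Terms with a scattering vertex.* Call a vertex *scattering* if its two indices are both in $B_F$ or both outside $B_F$. Such a vertex creates one excitation and annihilates one.

If exactly one vertex of $v$ is scattering, then one of its two indices is the only annihilated index or the only created index. Lemma 2.3(1) bounds all contractions by $\prec\hbar$.

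If both vertices are scattering, we use Lemma 2.3(2). When all four indices lie outside $B_F$, we also use $\|wK\|_2+\|w\eta\|_2\prec1$. The bound is again $\prec\hbar$.

The scattering part of the exchange term has kernel of norm at most $\|X_t\|\lesssim\hbar^{1/2}$.

*The quasi-bosonic part.* The rest of (2.13) is
$$
\sum G_{\alpha\beta}b_\alpha^*b_\beta+\frac12\sum\big(B_{\alpha\beta}b_\alpha^*b_\beta^*+\text{h.c.}\big)-b^*(\chi)-b(\chi).
$$
Each contraction of one of these kernels $Y$ falls into one of four cases.

1. All four indices of $\overline B$ form one group. The contraction is a constant.
2. Some group $J$ is neither a pair of $Y$ nor a set of four indices. The contraction is $\prec\|Y\|_J$. This is $\prec\hbar$ for $G$ and $\overline B$, and at most $\|X_t\|\lesssim\hbar^{1/2}$ for $\overline\chi$.
3. Every group is a pair of $Y$, but one group meets two indices of $K$ that do not form a pair. The contraction is $\prec\|Y\|_2|||K|||\prec\hbar^{1/2}$, by Lemmas 2.3 and 2.4 and (2.9).
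4. Every group is a pair of $Y$ and meets a pair of $K$ or $\eta$. We include here the terms with no annihilation operator.

The terms in case 4 are those that one would obtain for canonical bosons. Up to a constant, they sum to
$$
b^*\big((G+K\overline B)\eta-\chi-K\overline\chi\big)+\frac12\sum\big(B+GK+K\overline G+K\overline BK\big)_{\alpha\beta}b^*_\alpha b^*_\beta .
$$
By (1.5), this equals $i\partial_t\mathcal S$.

We have shown that $(\mathcal G-i\partial_t)e^{\mathcal S}\Omega=(c+R)e^{\mathcal S}\Omega$, where $R$ has degree at most twelve and kernels of norm $\prec\hbar^{1/2}$.

Now apply $\mathbf 1(\mathcal N\le n_*)$. Its commutator with $\mathcal G$ involves only the components with $n_*-1\le\mathcal N\le n_*+2$. It also involves only the terms of $\mathcal G$ that change $\mathcal N$, and these have polynomially bounded norms. By Lemma 2.6, the commutator gives a negligible error. The term with $R$ is bounded by (2.11) and Lemma 2.6. The time derivative of the normalization only changes $c$. ∎

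*Proof of Theorem 1.1.* By (2.9), $\Psi_t$ belongs to $H^1$, and it is continuously differentiable in $L^2$. The exact solution $\Phi_t$ is continuous in $H^2$ and continuously differentiable in $L^2$.

Since $\|\Psi_t\|=1$, the number $\langle\Psi_t,(\mathcal G_t-i\partial_t)\Psi_t\rangle$ is real. Lemma 2.7 then gives $|\operatorname{Im}c(t)|\prec\hbar^{1/2}$, so we may take $c(t)$ real.

Put $\vartheta_N(t)=-\int_0^tc(s)\,ds$ and $D_t=e^{i\vartheta_N(t)}\Psi_t-\Phi_t$. Then $D_0=0$ and $\|(\mathcal G_t-i\partial_t)D_t\|\prec\hbar^{1/2}$. Since $\mathcal G_t$ is symmetric,
$$
\frac d{dt}\|D_t\|^2\le2\|D_t\|\,\|(\mathcal G_t-i\partial_t)D_t\| .
$$
Hence $\|D_t\|\prec\hbar^{1/2}\lesssim N^{-1/6}$. ∎

*Proof of Corollary 1.2.* Let $\|O\|\le1$ and $\widetilde O=U_t^*OU_t$. The normal ordered operator $d\Gamma(\widetilde O)-\operatorname{tr}P\widetilde O$ has pair kernels of $\ell^2$ norm at most $N^{1/2}$, and scattering kernels of operator norm at most one. By (2.11) and Lemma 2.6, its expectation in $\Psi_t$ is $\prec N^{1/2}$.

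Replacing $\Psi_t$ by $\Phi_t$ changes this expectation by at most $CN^{1-\kappa}$. Duality gives the trace norm bound.

By Lemma 2.1 and stationary phase,
$$
\langle\varphi_q,\mathrm{Op}_\hbar(J)\varphi_q\rangle=\int J(x,u(t,x,\hbar q))\,r(t,x,\hbar q)^2\,dx+O(\hbar).
$$
The average over $q\in B_F$ is a Riemann sum for $\int Jf_t$. ∎

### 2.4 Proof of Theorem 1.4

As in [R], we first pass to the approximating vector and then reduce the observable to a linear field. Put
$$
\widetilde O=U_t^*OU_t,\qquad A=A_t(O),\qquad \mathcal O=d\Gamma(\widetilde O)-\operatorname{tr}P\widetilde O,\qquad \epsilon_N=\|O\|+\hbar .
$$
By Theorem 1.1, it suffices to compute $\phi(s)=\langle\Psi_t,e^{is\mathcal O}\Psi_t\rangle$.

Since $\|K\|\le\theta<1$, there is a unique $\zeta\in\mathfrak h$ with $\zeta-K\overline\zeta=A$, and $\|\zeta\|_2\lesssim1$. Define
$$
\mathfrak d=b(\zeta)-b^*(K\overline\zeta)=d\Gamma(Z),\qquad Z=\zeta^*-K\overline\zeta .
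$$
Here $\zeta$ and $K\overline\zeta$ are regarded as one-particle operators. Then $\mathfrak d+\mathfrak d^*=b^*(A)+b(A)$.

**Lemma 2.8** (Reduction to a linear field)**.** *We have*
$$
\|(\mathcal O-\mathfrak d-\mathfrak d^*)\Psi_t\|+\|(\mathfrak d-\langle\zeta,\eta\rangle)\Psi_t\|\prec\epsilon_N .
$$

*Proof.* The operator $\mathcal O-\mathfrak d-\mathfrak d^*$ consists of scattering terms whose kernels have norm at most $\|O\|$. The first bound follows from (2.11) and Lemma 2.6.

For the second, expand $b(\zeta)e^{\mathcal S}\Omega$ as in Lemma 2.7. The contractions of case 4 give $\langle\zeta,\eta\rangle+b^*(K\overline\zeta)$. Those of case 3 are $\prec|||K|||\prec\hbar$. Those of case 2 are controlled by the operator norm of $\zeta$, which satisfies
$$
\|\zeta\|\le\|A\|+\delta(K)\|\zeta\|_2\prec\epsilon_N .
$$
Lemma 2.6 handles the cutoff and the powers of $\mathcal N$. ∎

**Lemma 2.9** (The characteristic function)**.** *Uniformly in $s\in\mathbb R$,*
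$$
|\phi'(s)-(im_t-s\Sigma_t)\phi(s)|\prec\epsilon_N(1+s^2).
$$

*Proof.* Let $Z_s=e^{is\widetilde O}Ze^{-is\widetilde O}$, so that $e^{is\mathcal O}\mathfrak d^*=d\Gamma(Z_s)^*e^{is\mathcal O}$. Up to an error $\prec\epsilon_N$, Lemma 2.8 gives
$$
\phi'(s)=2i\operatorname{Re}\langle\zeta,\eta\rangle\,\phi(s)+i\big\langle d\Gamma(Z_s-Z)\Psi_t,\ e^{is\mathcal O}\Psi_t\big\rangle .
$$
Since $\eta=\mu-K\overline\mu$ and $K$ is symmetric, $2\operatorname{Re}\langle\zeta,\eta\rangle=m_t$.

We have $\|Z_s-Z\|_2\lesssim|s|\,\|O\|$. By (2.11) and Lemma 2.6, we may therefore replace $d\Gamma(Z_s-Z)$ by the scalar $\operatorname{tr}P(Z_s-Z)$, with an error $\prec|s|\epsilon_N$. Since $[\widetilde O,P]=A-A^*$, Taylor's formula in Hilbert–Schmidt norm gives
$$
\operatorname{tr}P(Z_s-Z)=\operatorname{tr}Z\big(e^{-is\widetilde O}Pe^{is\widetilde O}-P\big)=-is\operatorname{tr}Z(A-A^*)+O(s^2\|O\|).
$$
Finally, by (1.8),
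$$
\operatorname{tr}Z(A-A^*)=\langle\zeta,A\rangle+\langle A,K\overline\zeta\rangle=\|\zeta\|_2^2-\|K\overline\zeta\|_2^2=\Sigma_t .
$$
Inserting these identities in the formula for $\phi'$ proves the lemma. ∎

We have $\phi(0)=1$ and $\Sigma_t\ge0$. Integrating the inequality of Lemma 2.9 gives
$$
|\phi(s)-e^{ism_t-s^2\Sigma_t/2}|\prec\epsilon_N(1+|s|)^3 .
$$
Together with Theorem 1.1, this proves the first assertion of Theorem 1.4.

Now let $O=M^{-1/2}F$. Then $\|O\|\lesssim\hbar$, and $\|A_t(O)\|_2\lesssim1$ by Lemma 2.2(2). Proposition 1.3 gives $|m_t|\lesssim1$, and shows that $\Sigma_t$ is comparable to $\|A_t(O)\|_2^2$.

For the lower bound on $\|A_t(O)\|_2$, let $D=-i\hbar(\nabla F\cdot\nabla+\nabla\cdot\nabla F)$. By Lemma 2.1, $D\varphi_q=f_q\varphi_q$ with $f_q$ uniformly bounded in $C^6$. Hence $\|A_t(D)\|_2\lesssim M^{1/2}$ by Lemma 2.2(3). Since $[F,D]=2i\hbar|\nabla F|^2$,
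$$
2M\int|\nabla F|^2\rho_t=\big|\operatorname{tr}\omega_t[F,D]\big|\le2\|A_t(F)\|_2\,\|A_t(D)\|_2 .
$$
The density $\rho_t$ is bounded below and $F$ is not constant, so $\|A_t(F)\|_2\gtrsim M^{1/2}$. Lévy's continuity theorem now gives the convergence in distribution. ∎
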